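\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\bP}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbf D}\newcommand{\Pp}{\mathrm P_{\!\perp}}
\newcommand{\I}{\mathcal I}\newcommand{\Cs}{\mathcal C}\newcommand{\GC}{\mathcal{GC}}
\newcommand{\cN}{\mathcal N}\newcommand{\cM}{\mathcal M}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\OQ}{O_{\Q}}
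\newcommand{\bxi}{\boldsymbol\xi}\newcommand{\eps}{\varepsilon}
\newcommand{\sfg}{\mathsf g}\newcommand{\sfm}{\mathsf m}
\newcommand{\wick}[1]{{:}#1{:}}\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\avg}{avg}

\title[Sharp bounds for the stochastic Abelian-Higgs equations]
{Sharp global bounds for the stochastic Abelian-Higgs equations in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal dependence on time and on the order of the moment in the global
bounds of Bringmann and Cao for the stochastic Abelian-Higgs equations on $\T^2$ with
nonlinearity $|\phi|^{q-1}\phi$. For distributional data and uniformly in time, the
connection has Gaussian tails modulo gauge transformations. The $L^p(\Omega)$-norm of the
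scalar field at regularity $-\alpha$ is of order $p^{\theta}$, where
$\theta=\max(\frac1{q+1},\frac12-\frac{q-1}4\alpha)$. If gauge transformations are not
factored out, the connection grows like $\sqrt t$. We prove matching lower bounds for all
three statements, and exponential mixing on gauge orbits. The proof combines a change of
measure with Gaussian fields indexed by constant connections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local theory of the stochastic quantization equations of two-dimensional gauge
theories is well understood \cite{S21,CCHS22,BC23}. Estimates for long times are more
delicate, and they are usually much weaker than the energy suggests. This article is
concerned with optimal estimates for the stochastic Abelian-Higgs equations in the Coulomb
gauge. Without counterterms, they read
\begin{equation}\tag{SAH}\label{SAH}
\partial_tA=\Delta A-\Pp\Im(\bar\phi\,\D_A\phi)+\Pp\xi,\qquad
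\partial_t\phi=\D_A^2\phi-|\phi|^{q-1}\phi+\zeta .
\end{equation}

Bringmann and Cao \cite[Theorem 1.2]{BC24} proved that \eqref{SAH} is globally well-posed
for function-valued data. Their bound on $A(t)$ grows exponentially in $t$. Their gauge
invariant bounds are uniform in $t$, and give tails $\exp(-c\lambda^\eps)$ with a very
small $\eps>0$. In \cite[Remark 1.3]{BC24}, they point to three possible improvements:
distributional data, polynomial growth, and the tails $\exp(-c\lambda^2)$ for $A$ and
$\exp(-c\lambda^{q+1})$ for $\phi$. The last one is left as an open problem. For the
$\Phi^4_3$-measure, the corresponding tail bound is due to Hairer and Steele \cite{HS22}.

Later work has gone in two directions. On the dynamical side, Bringmann, Cao, Hairer and
Zhao \cite{BCHZ26} obtained global well-posedness, uniform-in-time estimates and a unique
invariant measure for the non-Abelian Yang-Mills-Higgs Langevin dynamics on $\T^2$. The pure
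Yang-Mills case had been treated in \cite{CS23}. On the static side, the Abelian-Higgs
measure of \cite{BFS81}, whose gauge field marginal was studied in \cite{CC24}, was given a
variational construction on $\T^2$ by Barashkov, Chandra, Chevyrev, Koller and Mohamed
\cite{BCCKM26}. They also obtain exponential integrability of this measure with the
exponents $2$ and $q+1$. He \cite{He26} proved tightness in infinite volume. The static
results do not concern solutions of \eqref{SAH}. To our knowledge, neither the sharp tails
nor the rate of growth of these solutions were known.

\begin{theorem}[Informal version]
Solutions of \eqref{SAH} with distributional data are global. Uniformly in time, their
tails are $\exp(-c\lambda^2)$ for $A$ modulo gauge transformations, and
$\exp(-c\lambda^{q+1})$ for $\phi$ at regularity $-\alpha$ if and only if
$\alpha\ge\frac2{q+1}$. The connection $A(t)$ itself is of size $\sqrt t$.
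\end{theorem}

The proof uses no information about a Gibbs measure, and it covers coupling constants for
which the equation is not of gradient type. It is also independent of the global estimates
in \cite{BC24,BCHZ26}.

\subsection{Setting}

Let $\T^2=(\R/2\pi\Z)^2$ and let $q\ge3$ be odd. The unknown is $U=(A,\phi)$, where $A$ is
$\R^2$-valued and divergence-free and $\phi$ is complex-valued. We write $\D_A=\nabla+iA$
and $\D_A^2=\D_A\cdot\D_A$, and $\Pp$ is the Leray projection. The space-time white noises
$\xi$ and $\zeta$ are independent and normalized as in \cite{BC24}. Thus the components of
$\xi$ are standard, and $\zeta=\frac1{2\pi}\sum_ne^{in\cdot x}\dot\beta_n$ with
independent complex Brownian motions satisfying $\E|\beta_n(t)|^2=t$.

Fix a smooth radial $\rho\colon\R^2\to[0,1]$ which equals $1$ for $|k|\le1$ and $0$ for
$|k|\ge\frac98$. Let $P_{\le N}$ have symbol $\rho(n/N)$, let $P_{>N}=1-P_{\le N}$, and set
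$\sigma_N^2=\frac1{8\pi^2}\sum_n\rho(n/N)^2\jp n^{-2}$. For $\sfg>0$, $\sfm\in\R$ and
dyadic $N$, we consider
\begin{equation}\tag{$\mathrm{SAH}_N$}\label{SAHN}
\begin{aligned}
\partial_tA&=\Delta A-\sfg\big(\Pp\Im(\bar\phi\,\D_A\phi)-\tfrac1{8\pi}A\big)
   +P_{\le N}\Pp\xi,\\
\partial_t\phi&=(\D_A^2+\sigma_N^2+\sfm)\phi-\wick{|\phi|^{q-1}\phi}+P_{\le N}\zeta,
\end{aligned}
\end{equation}
where Wick powers are complex Hermite polynomials with variance $\sigma_N^2$. A solution of
\eqref{SAH} means the limit of the solutions of \eqref{SAHN}. The equation of \cite{BC24}
has $\sfg=1$.\footnote{The mass counterterm is printed there as $2\sigma_N^2$ and is used
as the Wick constant of $|A|^2$. The symbol of $\Pp$ has rank one for $n\ne0$, so this
constant is $\sigma_N^2+O(1)$, which is the value we take.} With the present normalization
of $\zeta$, the formally reversible case is $\sfg=2$.

The group $\Z^2$ acts by $U^n=(A+n,e^{-in\cdot x}\phi)$. We use the gauge covariance from
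\cite[Theorem 4.2]{BC24}, whose proof does not depend on $\sfg$ or $\sfm$: if $U$ is the
local solution with data $U_0$ and noise $(\xi,\zeta)$, then $U^n$ is the local solution
with data $U_0^n$ and noise $(\xi,e^{-in\cdot x}\zeta)$. Let $\Cs^\alpha$ be the closure of
the smooth functions in $B^\alpha_{\infty,\infty}$. The gauge invariant norms of
\cite{BC24} are
\[
\|A\|_{\GC^{-\alpha}}=\inf_{n\in\Z^2}\|A+n\|_{\Cs^{-\alpha}},\qquad
\|\phi\|_{\GC^{-\alpha}}=\sup_{n\in\Z^2}\|e^{-in\cdot x}\phi\|_{\Cs^{-\alpha}}.
\]
Let $\mathcal X$ be the set of $U\in\Cs^{-\kappa}\times\Cs^{-\kappa}$ with
$\operatorname{div}A=0$ and $\|\phi\|_{\GC^{-\kappa}}<\infty$. We identify
$\mathcal X/\Z^2$ with the subset on which the spatial mean $\avg A$ lies in $[0,1)^2$. By
gauge covariance, the orbit $[U(t)]$ is a Markov process.

\subsection{Main results}

For $\alpha>0$, we define
\[
\theta(\alpha)=\max\Big(\frac1{q+1},\ \frac12-\frac{q-1}4\,\alpha\Big).
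\]

\begin{theorem}[Global bounds]\label{thm:main}
Let $\kappa>0$ be sufficiently small. For all $U_0\in\Cs^{-\kappa}\times\Cs^{-\kappa}$ with
$\operatorname{div}A_0=0$, the solutions of \eqref{SAHN} almost surely converge in
$C_{t,\mathrm{loc}}\Cs^{-\kappa}$ to a global solution. Suppose also that
\[
\cM:=\|A_0\|_{\GC^{-\kappa}}+\|\phi_0\|_{\GC^{-\kappa}}^3<\infty,
\]
and let $\alpha>0$ and $0<\omega<1$. Then the following hold for all $p\ge1$, with
constants independent of $p$, $t$ and $U_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{it:growth} \textup{(Diffusive growth)} For $t\ge0$,
\[
\E\big[\|A(t)\|_{\Cs^{-\kappa}}^p\big]^{1/p}
\le C\big(\|A_0\|_{\Cs^{-\kappa}}+\cM+\sqrt{p(1+t)}\big).
\]
\item\label{it:uniform} \textup{(Uniform bounds with sharp tails)} We have
\begin{alignat*}{2}
\E\big[\|A(t)\|_{\GC^{-\kappa}}^p\big]^{1/p}&\le Ce^{-\omega t}\cM+Cp^{1/2}
   &\qquad&(t\ge0),\\
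\E\big[\|\phi(t)\|_{\GC^{-\alpha}}^p\big]^{1/p}
   &\le C(e^{-\omega t}\cM)^{2\theta(\alpha)}+Cp^{\theta(\alpha)}&&(t\ge1).
\end{alignat*}
\item\label{it:mix} \textup{(Exponential mixing)} The process $[U(t)]$ has a unique
invariant probability measure $\pi$ on $\mathcal X/\Z^2$, and
$\|\operatorname{Law}[U(t)]-\pi\|_{\mathrm{TV}}\le Ce^{-ct}(1+\cM)$ for some $c>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality]\label{thm:lower}
For every $U_0\in\mathcal X$, we have
$\liminf_{t\to\infty}t^{-1}\E\|A(t)\|_{\Cs^{-\kappa}}^2>0$. For every $\alpha>0$ there is
$c>0$ such that, for all $t\ge2$ and $p\ge p_0(\cM,\alpha)$,
\[
\E\big[\|A(t)\|_{\GC^{-\kappa}}^p\big]^{1/p}\ge cp^{1/2},\qquad
\E\big[\|\phi(t)\|_{\GC^{-\alpha}}^p\big]^{1/p}\ge cp^{\theta(\alpha)}.
\]
\end{theorem}

\begin{remark} Some comments are in order.
\begin{enumerate}[label=(\alph*)]
\item (Comparison) In \cite[Theorem 1.2]{BC24}, the growth in time is $e^{Ct}$, and the
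moments of $A$ and $\phi$ are bounded by $p^{7/(2\kappa)}$ and $p^{1/\kappa}$. One feature
of that theorem is not recovered here. Its bound on $\phi$ has smaller powers of the data,
measured in stronger norms, in the decaying term.
\item (Tails) Part \ref{it:uniform} gives the tails $\exp(-c\lambda^2)$ and
$\exp(-c\lambda^{1/\theta(\alpha)})$, uniformly for $t\ge1$. Taking
$\alpha\ge\frac2{q+1}$ proves the bounds on linear observables predicted in
\cite[Remark 1.3(c)]{BC24}. By \ref{it:mix}, the upper and lower bounds pass to $\pi$.
\item (The threshold) For $\alpha<\frac2{q+1}$, the cheapest way to make $\phi$ large is a
tall and narrow bump. In \cite{BCCKM26}, the exponent $q+1$ is stated for the Gibbs measure
at every negative H\"older regularity. We do not identify $\pi$ with that measure, but the
bumps of Section \ref{sec:lower} suggest that the same threshold is needed there.
\end{enumerate}
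\end{remark}

\subsection{Overview of the argument}

To show that an event has probability at most $e^{-c\Lambda}$, we assume the contrary and
condition on it. The noise then becomes a white noise plus a drift whose squared
$L^2_{t,x}$-norm is $O(c\Lambda)$. This is the principle behind the Bou\'e-Dupuis formula
\cite{F85,BD98}, which was applied to Gibbs measures in \cite{BG20,BCCKM26} and to the
stochastic Burgers equation in \cite{DJP26}. If only the drift were present, the covariant
$L^r$-estimates of \cite{BC24} would bound $\|\phi\|_{L^{q+1}}^{q+1}$ and
$\|\bar\phi\,\D_A\phi\|_{L^2_{t,x}}^2$ by $O(c\Lambda)$, and $A$ would be of size
$\Lambda^{1/2}$ in $H^1$. These are the desired exponents. We must therefore show that the
white noise costs $o(\Lambda)$ in the presence of such a large connection.

For this, we let $B$ be a smoothing of $A$, and split $\zeta$ at each point according to
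whether its frequency $n$ satisfies $|n+B(t,x)|\le\mu$. The low frequencies are handled by
It\^o's formula, at a cost of $\mu^{4q/(q+1)}$. For the high frequencies, we solve the
linear equation for every \emph{constant} connection $b$ and then substitute $b=B(t,x)$.
This device is borrowed from quasilinear SPDEs \cite{OW19,GH19}. It costs about
$\mu^{-4}\|\nabla B\|_{L^4}^4\approx\mu^{-4}\Lambda^2$. Both costs are $o(\Lambda)$ if
$\mu$ is slightly larger than $\Lambda^{1/4}$. Since $b$ ranges over a two-dimensional set,
all stochastic estimates are explicit Fourier computations.

As in \cite{BC24}, frequencies above a large power $L$ of $\Lambda$ are perturbative. We
remove them by showing that the solution stays close to a solution of $(\mathrm{SAH}_L)$
with a bounded forcing. Finally, the growth rate $\sqrt t$ comes from mixing and charge
conjugation, which make $\avg A(t)$ a martingale up to an error with bounded moments.

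\subsection{Further discussion}

Three questions are left open. The first is whether $\pi$ is the Gibbs measure when
$\sfg=2$. The second is whether $\phi$ comes down from infinity, that is, whether its bound
in \ref{it:uniform} holds without the term involving $\cM$. The third is whether the
non-Abelian dynamics of \cite{BCHZ26} have Gaussian tails.

\section{Preliminaries}

In this section, we state the local theory, fix the parameters, and collect the
probabilistic tools. Constants may depend on $q,\sfg,\sfm$ and $\kappa$, and on a time
horizon $T\ge1$. We write $\I_s[f](t)=\int_s^te^{(t-t')\Delta}f(t')\,dt'$, $\I=\I_0$ and
$\bxi=(\Pp\xi,\zeta)$. The first component of any datum or forcing is divergence-free.

\subsection{Local theory}

We need a quantitative form of the local theory in \cite{BC23,BC24}. Its proof is given in
Appendix \ref{app}. Let $\kappa_0=\frac1{1000q}$.

\begin{proposition}[Local theory]\label{prop:local}
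There are $\eps_0\in(0,\frac{\kappa_0}2]$, $C_0\ge2$ and, for each $s\ge0$, an adapted,
non-decreasing, left-continuous process $(\cR_s(t))_{s\le t\le s+1}$ with
$\bP(\cR_s(s+1)>R)\le C_0\exp(-R^{2/q}/C_0)$, such that the following holds almost surely.
Let $R\ge C_0$, $\tau=R^{-C_0}$, $s'\le s+\tau$ and $\cR_s(s')\le R$. Suppose that
\[
|(y,f)|:=\|y\|_{\Cs^{-\kappa_0}}+\tau\|f\|_{L_t^\infty\Cs^{-\kappa_0}}\le R.
\]
Then \eqref{SAHN}, with data $y$ at time $s$ and additional forcing $f$, has a solution on
$[s,s']$ of the form
\[
\Phi^N_{s,t}(y,f)=e^{(t-s)\Delta}y+\I_s[f+P_{\le N}\bxi](t)+V^N(y,f)(t).
\]
The maps $V^N$ are $C^1$ with values in $C([s,s']\times\T^2)$. They are bounded by $1$,
are $1$-Lipschitz with respect to $|\cdot|$, and converge to a map $V^\infty$ with
$\|V^N-V^\infty\|_{L^\infty_{t,x}}\le N^{-\eps_0}$.
\end{proposition}

We omit $f$ from the notation when it vanishes. By the Borel-Cantelli lemma, almost surely
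$\cR_{k\tau}((k+1)\tau)\le R$ for all $k\tau\le T$ and all large integers $R$. Hence the
maps $\Phi^\infty$ concatenate to a maximal solution $U$, which exists as long as its
$\Cs^{-\kappa_0}$-norm is bounded. The difference $U-e^{t\Delta}U_0-\I[\bxi]$ is a
continuous function, and it is the locally uniform limit of its analogues for \eqref{SAHN}.

\subsection{Parameters}

We set $\delta=\frac1{20q}$ and $K=2q(C_0+2)/\eps_0$, and assume that
$0<\kappa\le\min(\frac{\kappa_0}2,\frac\delta{20K})$. Given a large number $\Lambda$, let
$L$ be the dyadic number in $[\Lambda^K,2\Lambda^K)$ and let
\[
R=\Lambda^{2q},\qquad\tau=R^{-C_0},\qquad\ell=\Lambda^{\delta/10},\qquad
t_*=\Lambda^{-1-4\delta}.
\]
We also use two decreasing frequency scales,
\[
\nu(t)=\big(t_*(t+t_*)\big)^{-1/4},\qquad\mu(t)=\Lambda^{2\delta}\nu(t).
\]
Their dependence on $t$ serves to accommodate rough data. For large $\Lambda$ and $t\le T$,
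we have $L^{\eps_0}\ge R^2/\tau$ and
\begin{equation}\label{eq:param}
\Lambda^{\frac14+3\delta}\lesssim\mu\le\Lambda,\qquad
\int_0^T\mu^{\frac{4q}{q+1}}\,dt\lesssim\Lambda^{1-\delta},\qquad
\|P_{\le L}f\|_{L^\infty}\le\ell\|f\|_{\Cs^{-\kappa}}.
\end{equation}

\subsection{Probability theory}

Let $\Q\ll\bP$ have a density depending only on the noise up to time $T$, and finite
relative entropy $\Ent(\Q)=\E_\Q\log\frac{d\Q}{d\bP}$. By Girsanov's theorem
\cite{F85,L13}, there are adapted drifts $h$ and $u$ such that $\xi_\Q=\xi-h$ and
$\zeta_\Q=\zeta-u$ are independent white noises under $\Q$ for the original filtration, and
\begin{equation}\label{eq:follmer}
\E_\Q\big[\tfrac12\|h\|_{L^2_{t,x}}^2+\|u\|_{L^2_{t,x}}^2\big]\le\Ent(\Q).
\end{equation}
Every deterministic $(h,u)\in L^2_{t,x}$ arises in this way, with equality. For every event
$\Omega'$, the entropy inequality gives
\begin{equation}\label{eq:entropy}
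\Q(\Omega')\log\frac1{\bP(\Omega')}\le\Ent(\Q)+1.
\end{equation}

We write $Y=\OQ(a)$ if for every $\eps>0$ there are $C$ and $\Lambda_0$ such that
$\Q(|Y|>Ca)\le\eps$ whenever $\Lambda\ge\Lambda_0$. Here $C$ and $\Lambda_0$ may depend on
$T$ and on the exponents of the norms. They do not depend on the objects $U_0$, $\Q$ and
$E$ in Hypothesis \ref{hyp} below.

\begin{lemma}[Lenglart's inequality]\label{lem:lenglart}
Suppose that $0\le Y_t\le J_t+M_t$ up to a bounded stopping time $\varsigma$. Here $J$ is
continuous, adapted and non-decreasing, and $M$ is a continuous $\Q$-local martingale with
$M_0=0$. If $J_\varsigma=\OQ(a)$, then $\sup_{t\le\varsigma}Y_t=\OQ(a)$.
\end{lemma}

\begin{proof}
Until $J$ exceeds $Ca$, the process $Ca+M$ is a non-negative local martingale which
dominates $Y$. Apply the maximal inequality to it.
\end{proof}

\section{Stochastic objects for constant connections}\label{sec:objects}

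In this section, we estimate the linear object and its current simultaneously for all
constant connections $b\in\R^2$. Let
$\mathcal G(t,s,k)=e^{-(t-s)|k|^2}\big(1-\rho(k/\mu(s))\big)$ and define
\begin{align*}
Z_b(t,x)&=\frac1{2\pi}\sum_n\rho(n/L)e^{in\cdot x}\int_0^t\mathcal G(t,s,n+b)\,d\beta_n(s),\\
d\eta_b(t,x)&=\frac1{2\pi}\sum_n\rho(n/L)\,\rho\Big(\frac{n+b}{\mu(t)}\Big)
   e^{in\cdot x}\,d\beta_n(t).
\end{align*}
Then, at each point $x$,
\begin{equation}\label{eq:Zb}
dZ_b=(\D_b^2Z_b+P_{\le L}\zeta)\,dt-d\eta_b,\qquad
d\langle\eta_b,\bar\eta_b\rangle\lesssim\mu^2\,dt.
\end{equation}
We further set
\[
j_b(t)=\E\Im(\bar Z_b\D_bZ_b),\qquad W_b=\I\big[\Im(\bar Z_b\D_bZ_b)-j_b\big],\qquad
X=P_{\le L}\I[\Pp\xi].
\]

\begin{lemma}[Non-resonant parts]\label{lem:objects}
With probability tending to one as $\Lambda\to\infty$,
\begin{equation}\label{eq:objects}
|X|+\sum_{m=0}^2\mu(t)^m\big(|\nabla_b^mZ_b|+|\nabla_b^mW_b|
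   +|\nabla_x\nabla_b^mW_b|\big)\le\ell
\end{equation}
for all $t\le T$, $x\in\T^2$ and $|b|\le R^2$.
\end{lemma}

\begin{proof}
Since $\mu$ decreases, $\mathcal G(t,s,k)$ vanishes for $|k|\le\mu(t)$. Moreover,
$|\nabla_k^m\mathcal G|\lesssim|k|^{-m}e^{-(t-s)|k|^2/2}$. Each derivative in $b$ therefore
gains a factor $\mu(t)^{-1}$, and $\E|\nabla_b^mZ_b|^2\lesssim\mu(t)^{-2m}\log L$.

The Fourier coefficients of $Z_b$ are independent. The current is a bilinear expression in
them with symbol $\frac12(k+k')$, where $k,k'\in\Z^2+b$ and $1\le|k|,|k'|\le2L$. By Wick's
theorem,
\begin{align}
\mu(t)^{2m}\,\E|\nabla_b^m\widehat W_b(t,n)|^2
&\lesssim\sum_{k-k'=n}\frac{|k|^2+|k'|^2}{|k|^2|k'|^2}\int_0^t\!\!\int_0^t
 e^{-(2t-s-s')|n|^2-\frac12|s-s'|(|k|^2+|k'|^2)}\,ds\,ds'\notag\\
&\lesssim\jp n^{-2}\sum_{k-k'=n}|k|^{-2}|k'|^{-2}.\label{eq:Wvar}
\end{align}
After multiplication by $\jp n^2$, the sum over $n$ is $O(\log^2L)$.

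Thus each field in \eqref{eq:objects}, including its weight, is $O(\log L)$ in
$L^2(\Omega)$ and lies in a Wiener chaos of order at most two. As there are only $O(L^2)$
modes, its increments in $z=(t,x,b)$ are bounded in $L^2(\Omega)$ by $L^C|z-z'|^{1/2}$. We
interpolate between these two bounds, and apply hypercontractivity and Kolmogorov's
criterion with a high moment on $O(R^4)$ unit cubes. The expected supremum is then
$O(L^\eps)$ for every $\eps>0$, which suffices.
\end{proof}

The next lemma shows that the mean of the current cancels the counterterm. The constant is
the one computed in \cite[Section 4]{BC24}.

\begin{lemma}[Resonant part]\label{lem:resonant}
For $|b|\le R^2$, we have $|j_b(t)-\frac b{8\pi}|\lesssim\log L+R^2e^{-tL^2}$.
\end{lemma}

\begin{proof}
With $v(k)=\int_0^t\mathcal G(t,s,k)^2ds$, we have
$j_b=(2\pi)^{-2}\sum_{k\in\Z^2+b}\rho^2(\frac{k-b}L)\,k\,v(k)$. The summand is supported in
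$1\le|k|\le2L$ and has gradient $O(|k|^{-2})$. Replacing the sum by an integral therefore
costs $O(\log L)$. Since $kv(k)$ is odd, we may then replace $\rho^2(\frac{k-b}L)$ by
$\rho^2(\frac{k-b}L)-\rho^2(\frac kL)$. This difference is supported in
$\frac34L\le|k|\le2L$, where $v(k)=(1-e^{-2t|k|^2})/(2|k|^2)$. By Taylor's formula and
scaling, the integral equals
\[
-\frac1{8\pi^2}\int_{\R^2}\big(b\cdot\nabla\rho^2(k)\big)\frac k{|k|^2}\,dk
+O\big(|b|^2/L+|b|e^{-tL^2}\big).
\]
In polar coordinates, the first term is $b/(8\pi)$. Finally, $|b|^2\le L$.
\end{proof}

\section{Covariant estimates under a change of measure}\label{sec:apriori}

This section contains the main estimate. Throughout, we work under the following hypothesis.

\begin{hypothesis}\label{hyp}
The data satisfy $\|A_0\|_{\Cs^{-\kappa}}^2\le\Lambda$,
$\|\phi_0\|_{\Cs^{-\kappa}}\le\Lambda$ and $\|P_{\le L}\phi_0\|_{L^4}^4\lesssim\Lambda$.
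The measure $\Q$ and the number $E\in[\Lambda^{1-\kappa/4},\Lambda]$ satisfy
$\Ent(\Q)\le\Lambda$ and $\E_\Q\|u\|_{L^2_{t,x}}^2\le E$.
\end{hypothesis}

\begin{proposition}[Main estimate]\label{prop:main}
With $\Q$-probability tending to one uniformly as $\Lambda\to\infty$, the solution exists
on $[0,T]$. It satisfies
\begin{equation}\label{eq:mainA}
\sup_{t\le T}\big\|A(t)-e^{t\Delta}A_0-\I[\Pp\xi](t)\big\|_{\Cs^{-\kappa}}=\OQ(E^{1/2}).
\end{equation}
For each $t\in[1,T]$, there is a decomposition $\phi(t)=\phi^\flat+\phi^\sharp$ such that,
for all $q+1\le r<\infty$ and $\alpha>0$,
\begin{equation}\label{eq:mainphi}
\|\phi^\flat\|_{L^r}^r=\OQ\big(E\Lambda^{\frac{r-q-1}2}\big),\qquad
\|\phi^\sharp\|_{\GC^{-\alpha}}=\OQ(1),
\end{equation}
with constants independent of $t$.
\end{proposition}

The proof is completed in Subsection \ref{sec:proofmain}.

\subsection{Removing the high frequencies}

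Let $U^{\mathrm{hi}}=P_{>L}(e^{t\Delta}U_0+\I[\bxi])$, $U^{\mathrm{lo}}=U-U^{\mathrm{hi}}$
and $t_k=k\tau$. Let $\varsigma_0$ be the minimum of $T$ and the first time at which one of
the following occurs:
\begin{equation}\label{eq:stop0}
\cR_{t_k}(t)>R\ \text{ with }t\in[t_k,t_{k+1}],\qquad
\|U^{\mathrm{hi}}(t)\|_{\Cs^{-\kappa_0}}>RL^{-\eps_0},\qquad
\|U(t)\|_{\Cs^{-\kappa_0}}>\tfrac R2 .
\end{equation}
By Proposition \ref{prop:local} and the Gaussian tails of $\I[\bxi]$ in
$C_t\Cs^{-\kappa_0/2}$, the first two occur before time $T$ with $\bP$-probability at most
$e^{-\Lambda^2}$. By \eqref{eq:entropy}, their $\Q$-probability is $O(1/\Lambda)$.

\begin{lemma}[Shadowing]\label{lem:shadow}
On $[0,\varsigma_0]$, there is an adapted solution $\tilde U=(\tilde A,\tilde\phi)$ of
$(\mathrm{SAH}_L)$, with data $P_{\le L}U_0$ and an additional forcing $f=(f_1,f_2)$, such
that $|f|\le1$ and $|\tilde U-U^{\mathrm{lo}}|\le1$ pointwise.
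\end{lemma}

\begin{proof}
Put $y_k=U^{\mathrm{lo}}(t_k)$. For $t\in[t_k,t_{k+1}]$, the linear terms in Proposition
\ref{prop:local} cancel, so that
\[
U^{\mathrm{lo}}(t)-\Phi^L_{t_k,t}(y_k)=V^\infty(U(t_k))(t)-V^L(y_k)(t).
\]
This is bounded pointwise by $2RL^{-\eps_0}\le2\tau/R$. Starting from $\tilde U(0)=y_0$, we
define
\[
\tilde U(t)=\Phi^L_{t_k,t}\Big(\tilde U(t_k)+\frac{t-t_k}\tau\big(y_k-\tilde U(t_k)\big)\Big),
\qquad t\in[t_k,t_{k+1}].
\]
Then $\tilde U(t_{k+1})=\Phi^L_{t_k,t_{k+1}}(y_k)$, and hence
$|\tilde U(t_k)-y_k|\le2\tau/R$ for every $k$. By the chain rule, $\tilde U$ solves
$(\mathrm{SAH}_L)$ with the forcing
$f=\tau^{-1}\partial_y\Phi^L_{t_k,t}[y_k-\tilde U(t_k)]$. Since $\partial_y\Phi^L$ is
uniformly bounded on $L^\infty$, both claims follow.
\end{proof}

\subsection{Ansatz}

From now on, the objects of Section \ref{sec:objects} are built from $\xi_\Q$ and
$\zeta_\Q$, and we abbreviate $\D=\D_{\tilde A}$. We decompose $\tilde A=B+S$, where
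\begin{equation}\label{eq:B}
(\partial_t-\Delta+\nu^2)B=\nu^2\tilde A,\qquad B(0)=0.
\end{equation}
Both $B$ and $S$ are adapted and divergence-free, and $|B|\lesssim\nu(0)^2R\ll R^2$ on
$[0,\varsigma_0]$. A subscript $B$ on an object indexed by $b$ denotes its evaluation at
$b=B(t,x)$. We set
\[
\cZ=Z_B,\qquad\psi=\tilde\phi-\cZ,\qquad\Gamma_j=(\nabla_bZ)_B\cdot\partial_jB,\qquad
\Gamma'=\sum_j(\nabla_b^2Z)_B(\partial_jB,\partial_jB).
\]
All error terms will be bounded in terms of
\[
\Theta=1+|S|+\mu^{-1}|\nabla B|+\mu^{-1/2}\big(|\partial_tB|+|\Delta B|\big)^{1/2}.
\]
Since $\tilde U$ is a continuous function, parabolic regularity shows that $\partial_tB$,
$\nabla^2B$ and $\nabla\tilde\phi$ lie in $L^r_{t,x}$ for all $r<\infty$. This justifies
the computations below. The pointwise bounds in this subsection hold as long as
\eqref{eq:objects} does.

\subsubsection{The equation for $\psi$}
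The chain rule and $\operatorname{div}B=\operatorname{div}S=0$ give
\begin{gather*}
\D_B\cZ=(\D_bZ_b)_B+\Gamma,\qquad
\D_B^2\cZ=(\D_b^2Z_b)_B+2\D_B\cdot\Gamma-(\nabla_bZ)_B\cdot\Delta B-\Gamma',\\
\D^2\cZ=\D_B^2\cZ+2i\D\cdot(S\cZ)+|S|^2\cZ .
\end{gather*}
Since $B$ is adapted and absolutely continuous in time, the It\^o-Wentzell formula gives
$d\cZ=(dZ_b)_B+(\nabla_bZ)_B\cdot\partial_tB\,dt$. Together with \eqref{eq:Zb}, we obtain
\begin{equation}\label{eq:psi}
d\psi=\big(\D^2\psi-|\psi|^{q-1}\psi+\D\cdot G+H+\mathcal P+P_{\le L}u\big)dt+d\eta_B,
\qquad\psi(0)=P_{\le L}\phi_0,
\end{equation}
where $d\eta_B$ is an It\^o differential and
\begin{gather*}
G=2iS\cZ+2\Gamma,\qquad
H=|S|^2\cZ-2iS\cdot\Gamma-(\nabla_bZ)_B\cdot(\partial_t+\Delta)B-\Gamma',\\
\mathcal P=|\psi|^{q-1}\psi-\wick{|\tilde\phi|^{q-1}\tilde\phi}
   +(\sigma_L^2+\sfm)\tilde\phi+f_2 .
\end{gather*}
By \eqref{eq:objects} and $\sigma_L^2\lesssim\log L$,
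\begin{equation}\label{eq:GH}
|G|\lesssim\ell\Theta,\qquad|H|\lesssim\ell\Theta^2,\qquad
|\mathcal P|\le\tfrac12|\psi|^q+C\ell^q.
\end{equation}

\subsubsection{The equation for $\tilde A$}
The difference $\Im(\bar\psi\D\cZ)-\Im(\bar\cZ\D\psi)$ is a gradient. Hence, modulo
gradients,
\begin{align*}
\Im(\bar{\tilde\phi}\,\D\tilde\phi)-\tfrac1{8\pi}\tilde A
={}&\big((\partial_t-\Delta)W_b\big)_B+\big(j_B-\tfrac1{8\pi}B\big)
  +\big(|\cZ|^2-\tfrac1{8\pi}\big)S\\
&+\Im(\bar\cZ\Gamma)+\Im\big((2\bar\cZ+\bar\psi)\D\psi\big).
\end{align*}
By the chain rule, $(\partial_t-\Delta)(W_B)-((\partial_t-\Delta)W_b)_B$ equals
\[
(\nabla_bW)_B\cdot(\partial_t-\Delta)B
-\sum_j\Big(2(\partial_j\nabla_bW)_B\cdot\partial_jB
  +(\nabla_b^2W)_B(\partial_jB,\partial_jB)\Big)=O(\ell\Theta^2).
\]
Using Lemma \ref{lem:resonant}, we conclude that $\tilde A=A^{(0)}+A^{(1)}+A^{(2)}$ with
\begin{equation}\label{eq:A}
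A^{(0)}=e^{t\Delta}P_{\le L}A_0,\qquad A^{(1)}=\I[\Pp(F+P_{\le L}h)],\qquad
A^{(2)}=X-\sfg\Pp(W_B),
\end{equation}
where $F$ collects the remaining terms and $f_1$, and satisfies
\begin{equation}\label{eq:F}
|F|\lesssim(\ell+|\psi|)|\D\psi|+\ell^2\Theta^2+R^2e^{-tL^2}.
\end{equation}

We let $\varsigma$ be the minimum of $\varsigma_0$, the first time at which
\eqref{eq:objects} fails, and the first time at which
$\int_0^t(\|F\|_{L^2}^2+\|h\|_{L^2}^2)$ reaches $\ell\Lambda$. Unless stated otherwise,
space-time norms are taken over $[0,\varsigma]\times\T^2$.

\subsection{Estimates of $B$ and $S$}

\begin{lemma}\label{lem:Theta}
It holds that $\|\ell\Theta\|_{L^4_{t,x}}^4\lesssim\Lambda^{1-3\delta}$.
\end{lemma}

\begin{proof}
Since $\ell^{10}=\Lambda^\delta$, it suffices to show
$\|\Theta\|_{L^4_{t,x}}^4\lesssim\ell^6\Lambda^{1-4\delta}$. By the linearity of
\eqref{eq:B}, we can write $A^{(i)}=B^{(i)}+S^{(i)}$ and treat the contributions separately.

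\emph{The initial data.} With $\gamma(t)=\int_0^t\nu^2=2(\sqrt{1+t/t_*}-1)$, we have
$S^{(0)}=e^{-\gamma}A^{(0)}$ and $B^{(0)}=(1-e^{-\gamma})A^{(0)}$. We use
$|A^{(0)}|\le\ell\Lambda^{1/2}$, $1-e^{-\gamma}\le\min(1,t/t_*)$ and
$\nu^2e^{-\gamma}\lesssim(t+t_*)^{-1}$. The smoothing of the heat flow then gives
\[
(t+t_*)^{1/2}|\nabla B^{(0)}|+(t+t_*)\big(|\partial_tB^{(0)}|+|\Delta B^{(0)}|\big)
\lesssim\ell\Lambda^{1/2}.
\]
The contributions of the last three summands of $\Theta$ are therefore at most constant
multiples of $\ell^4\Lambda^2t_*$, of $\ell^4\Lambda^{2-8\delta}t_*\log\Lambda$, and of
$\ell^2\Lambda^{1-4\delta}$. All three are acceptable.

\emph{The terms $S^{(1)}$ and $S^{(2)}$.} We test
$(\partial_t-\Delta+\nu^2)S^{(1)}=\Pp(F+P_{\le L}h)$ with $\nu^2S^{(1)}$. Since $\nu$
decreases,
\[
\|\nu S^{(1)}\|_{L_t^\infty L_x^2}^2+\|\nu\nabla S^{(1)}\|_{L^2_{t,x}}^2
+\|\nu^2S^{(1)}\|_{L^2_{t,x}}^2\lesssim\ell\Lambda .
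\]
Ladyzhenskaya's inequality yields
$\|S^{(1)}\|_{L^4_{t,x}}^4\lesssim\nu(T)^{-4}\ell^2\Lambda^2\lesssim\ell^2\Lambda^{1-4\delta}$.
The solution map of \eqref{eq:B} is a contraction on $L^\infty_tL^4_x$, and $\Pp$ is bounded
on $L^4$. Hence $\|S^{(2)}\|_{L^\infty_tL^4_x}\lesssim\ell$.

\emph{The term $B'=B^{(1)}+B^{(2)}$.} We have
$(\partial_t-\Delta)B'=\nu^2(S^{(1)}+S^{(2)})$. The energy estimate at the level of $H^1$
and Ladyzhenskaya's inequality give
\[
\|\partial_tB'\|_{L^2_{t,x}}^2+\|\Delta B'\|_{L^2_{t,x}}^2+\|\nabla B'\|_{L^4_{t,x}}^2
\lesssim\ell\Lambda+\ell^2\int_0^T\nu^4\,dt\lesssim\ell^3\Lambda^{1+4\delta}.
\]
Since $\mu^4\gtrsim\Lambda^{1+12\delta}$, the contribution of $B'$ is
$O(\ell^6\Lambda^{1-4\delta})$.
\end{proof}

\subsection{Estimates of $\psi$}

Let $Y_r=\|\psi\|_{L^r}^r$ and $\cD_r=\int(|\psi|^{r-2}|\D\psi|^2+|\psi|^{r+q-1})\,dx$.

\begin{lemma}\label{lem:psi}
On $[0,\varsigma]$, we have
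\begin{gather}
\int\cD_2\,dt=\OQ(\Lambda^{2/3}),\qquad\int\cD_4\,dt=\OQ(Y_4(0)+E),\qquad
\int_{t\ge\Lambda^{-1/4}}\cD_4\,dt=\OQ(E),\label{eq:diss}\\
\sup_tY_{q+1}=\OQ(Y_{q+1}(0)+E).\label{eq:Yq}
\end{gather}
Furthermore, for all $q+1\le r<\infty$,
\begin{equation}\label{eq:Yr}
\sup_{t\ge1}Y_r=\OQ\big(E\Lambda^{\frac{r-q-1}2}\big),\qquad\sup_tY_r=\OQ(\Lambda^{2r}).
\end{equation}
\end{lemma}

\begin{proof}
Set $\cH=\ell^2\Theta^2+\ell^q+|P_{\le L}u|$ and
$\cE(t)=\|\cH(t)\|_{L^2}^2+\mu(t)^{4q/(q+1)}$. By Lemma \ref{lem:Theta} and
\eqref{eq:param}, we have $\int_0^\varsigma\cE\,dt=\OQ(E)$.

Let $r\ge2$ be even. We apply It\^o's formula for $L^r$-norms \cite{K10} to
\eqref{eq:psi}. As in \cite[Section 6.3]{BC24}, we integrate by parts covariantly and use
$|\nabla|\psi||\le|\D\psi|$, so that $\tilde A$ itself never appears. By \eqref{eq:Zb} and
\eqref{eq:GH}, there is a local martingale $M$ with
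\begin{equation}\label{eq:ito}
dY_r+\tfrac r2\cD_r\,dt\le C\int\big(\mu^2|\psi|^{r-2}+(1+|\psi|^{r-1})\cH\big)dx\,dt+dM .
\end{equation}
We claim that this implies
\begin{equation}\label{eq:ito2}
dY_r+\tfrac12\cD_r\,dt\le Ce_r\,dt+dM,\qquad
e_r=\begin{cases}\cE^{\frac{r+q-1}{2q}},&r\le q+1,\\
\cE\big(\Lambda^{\frac{r-q-1}2}+Y_{r-2}\big),&r\ge q+3.\end{cases}
\end{equation}
For $r\le q+1$, this is Young's inequality against $|\psi|^{r+q-1}$. For $r\ge q+3$, the
same inequality turns the It\^o correction into
$\mu^{2(r+q-1)/(q+1)}\le\cE\Lambda^{(r-q-1)/2}$. For the other term, the embedding
$W^{1,1}\hookrightarrow L^2$ gives $\||\psi|^{r-1}\|_{L^2}^2\lesssim(1+\cD_r)Y_{r-2}$, and
we use the Cauchy-Schwarz inequality. This proves \eqref{eq:ito2}.

By Lemma \ref{lem:lenglart}, the bound $\int e_r\,dt=\OQ(a)$ implies
\begin{equation}\label{eq:conseq1}
\sup_tY_r+\int\cD_r\,dt=\OQ(Y_r(0)+a).
\end{equation}
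To remove the initial data, let $s\le1$ and multiply \eqref{eq:ito2} by
$\chi(t)=\min(1,(2t/s-1)_+)^k$, where $k=1+\frac r{q-1}$. Since
$Y_r^{(r+q-1)/r}\lesssim\cD_r$, Young's inequality gives
$\chi'Y_r\le\frac14\chi\cD_r+Cs^{-k}\mathbf 1_{[s/2,s]}$. Thus the bound
$\int_{t\ge s/2}e_r\,dt=\OQ(a)$ implies
\begin{equation}\label{eq:conseq2}
\sup_{t\ge s}Y_r+\int_{t\ge s}\cD_r\,dt=\OQ\big(s^{-\frac r{q-1}}+a\big).
\end{equation}
We have $e_2\le\cE^{2/3}$, $e_4\le e_{q+1}=\cE$ and $Y_2(0)\lesssim\Lambda^{1/2}$. This
proves \eqref{eq:diss} and \eqref{eq:Yq}. Induction over even $r\ge q+1$ in
\eqref{eq:conseq2} proves the first bound in \eqref{eq:Yr} on $\{t\ge s\}$, for every fixed
$s>0$. The second follows by induction in \eqref{eq:conseq1}, since
$|\psi(0)|\le\ell\Lambda$. H\"older's inequality extends both bounds to real $r$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:proofmain}

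By \eqref{eq:F}, Lemma \ref{lem:Theta} and \eqref{eq:diss},
\begin{equation}\label{eq:Fbound}
\|F\|_{L^2_{t,x}}^2=\OQ(Y_4(0)+E)=\OQ(\Lambda),\qquad
\|\mathbf 1_{t\ge\Lambda^{-1/4}}F\|_{L^2_{t,x}}^2=\OQ(E).
\end{equation}
Also $\|h\|_{L^2_{t,x}}^2=\OQ(\Lambda)$ by \eqref{eq:follmer}. The heat flow maps $L^2$ to
$\Cs^{-\kappa}$ with norm $O(t^{-(1-\kappa)/2})$, so that
\begin{equation}\label{eq:heat}
\|\I[\mathbf 1_{[0,s]}g]\|_{C_t\Cs^{-\kappa}}\lesssim s^{\kappa/2}\|g\|_{L^2_{t,x}}.
\end{equation}
Hence $\|\tilde A\|_{C_t\Cs^{-\kappa}}=\OQ(\Lambda^{1/2})$. By \eqref{eq:Yr} with
$r=2/\kappa_0$, we also have $\|\tilde\phi\|_{C_t\Cs^{-\kappa_0}}=\OQ(\Lambda^2)$. With
$\Q$-probability tending to one, neither the threshold $\ell\Lambda$ nor the threshold $R/2$
is therefore reached at time $\varsigma$. The other stopping conditions were dealt with in
Lemma \ref{lem:objects} and after \eqref{eq:stop0}. Thus $\Q(\varsigma=T)\to1$.

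On this event, Lemma \ref{lem:shadow} and \eqref{eq:A} show that
\[
A-e^{t\Delta}A_0-\I[\Pp\xi]=\I[\Pp F]-\sfg\Pp(W_B)+O_{L^\infty}(1).
\]
By \eqref{eq:Fbound} and \eqref{eq:heat}, its norm in $C_t\Cs^{-\kappa}$ is
$\OQ(\Lambda^{1/2-\kappa/8}+E^{1/2}+\ell)$. This proves \eqref{eq:mainA}.

For $t\ge1$, let $\phi^\sharp=P_{>L}\I[\zeta_\Q](t)$. Then
$\phi^\flat=\psi(t)+P_{>L}\I[u](t)+O_{L^\infty}(\ell)$. Since $\I$ maps $L^2_{t,x}$ to
$C_tH^1$, we have $\|P_{>L}\I[u](t)\|_{L^r}^r\lesssim L^{-2}\|u\|_{L^2_{t,x}}^r$. As
$L\ge\Lambda^q$, the bound on $\phi^\flat$ follows from \eqref{eq:Yr}. The Littlewood-Paley
piece of $e^{-in\cdot x}\phi^\sharp$ at frequency $N$ is a Gaussian field with variance
$\lesssim\log(2N)\min(1,N/|n|)^2$. By Bernstein's inequality, for large $r$,
\[
\E_\Q\|\phi^\sharp\|_{\GC^{-\alpha}}^r
\lesssim\sum_{N,n}N^{2-\alpha r}\log^{r/2}(2N)\min(1,N/|n|)^r\lesssim1 .
\]
This completes the proof. \qed

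\section{Decay estimates and mixing}

We first convert Proposition \ref{prop:main} into a tail bound under $\bP$, and then show
that nearby transition probabilities overlap. Theorem \ref{thm:main} is proved in
Subsection \ref{sec:proofthm}.

\subsection{Decay on bounded time intervals}

We measure the size of a state by the gauge invariant quantities
\[
\cN(\phi)=\|\phi\|_{\GC^{-\kappa}}+\inf_{\phi=\phi^\flat+\phi^\sharp}
\big(\|\phi^\flat\|_{L^4}^4+\|\phi^\sharp\|_{\GC^{-\kappa}}^6\big),\qquad
\cN(U)=\max\big(1,\|A\|_{\GC^{-\kappa}}^2,\cN(\phi)\big).
\]
Note that $\cN(U_0)\lesssim1+\cM^2$.

\begin{proposition}[Tail estimate]\label{prop:tail}
For all $T\ge1$ and $\alpha,\eps>0$, there are $c,\Lambda_0>0$ with the following property.
If $\Lambda\ge\max(\Lambda_0,\cN(U_0))$ and $t\in[1,T]$, then with probability at least
$1-e^{-c\Lambda}$ the solution exists on $[0,T]$ and
\[
\sup_{s\le T}\|A(s)-e^{s\Delta}A_0\|_{\Cs^{-\kappa}}\le\eps\Lambda^{1/2},\qquad
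\|\phi(t)\|_{\GC^{-\alpha}}\le\eps\Lambda^{\theta(\alpha)},\qquad
\cN(\phi(t))\le\eps\Lambda .
\]
\end{proposition}

\begin{proof}
The statement is gauge invariant, so we may assume $\|A_0\|_{\Cs^{-\kappa}}^2\le\Lambda$.
By \eqref{eq:param},
$\|P_{\le L}\phi_0\|_{L^4}\lesssim\Lambda^{1/4}+\ell\Lambda^{1/6}\lesssim\Lambda^{1/4}$.
Suppose that the conclusion fails on an event of probability greater than $e^{-c\Lambda}$,
and let $\Q$ be $\bP$ conditioned on this event. Then $\Ent(\Q)\le c\Lambda$, so Hypothesis
\ref{hyp} holds with $E=c\Lambda$ once $\Lambda$ is large.

By \eqref{eq:follmer} and \eqref{eq:heat}, $\I[\Pp\xi]=\I[\Pp\xi_\Q]+\I[\Pp h]$ is
$\OQ(E^{1/2})$ in $C_t\Cs^{-\kappa}$. Let $r=\max(q+1,2/\alpha)$. Then
$L^r\hookrightarrow\GC^{-\alpha}$ by Bernstein's inequality, and
$\frac{r-q+1}{2r}=\theta(\alpha)$. By Proposition \ref{prop:main}, the three quantities in
the statement are
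\[
\OQ(c^{1/2}\Lambda^{1/2}),\qquad\OQ(c^{1/r}\Lambda^{\theta(\alpha)}),\qquad\OQ(c\Lambda),
\]
with constants independent of $c$. For small $c$ and large $\Lambda$, the conclusion thus
holds with positive $\Q$-probability. This contradicts the definition of $\Q$.
\end{proof}

\subsection{Overlap of transition probabilities}

The next lemma trades a change of the data for a shift of the noise. This idea underlies
the proof of the strong Feller property in \cite{HM18}. Global existence, which is used
here, is the first step of Subsection \ref{sec:proofthm}. We normalize the total variation
distance to be at most $1$.

\begin{lemma}\label{lem:overlap}
For every $R_0$ there is $\eps>0$ such that, if $U$ and $U'$ have data $y$ and $y'$ of
$\Cs^{-\kappa}$-norm at most $R_0$, then
$\|\operatorname{Law}U(t)-\operatorname{Law}U'(t)\|_{\mathrm{TV}}\le1-\eps$ for all $t\ge1$.
\end{lemma}

\begin{proof}
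In this proof, $R\gg R_0$ is chosen so that $\Omega_0=\{\cR_0(1)\le R\}$ has probability at
least $\frac34$, and $\tau=R^{-C_0}$. It suffices to consider $t=\tau$. Let
$\chi(t)=(2t/\tau-1)_+$ and
\[
f^N(t)=\mathbf 1_{\{\cR_0(t)\le R\}}\,\chi'(t)\,
\partial_y\Phi^N_{0,t}\big(y'+\chi(t)(y-y')\big)[y-y'].
\]
This process is adapted. It satisfies
$\tau\|f^N\|_{L^\infty_t\Cs^{-\kappa_0}}\lesssim R_0$ and $|f^N|\le C(R)$, uniformly in
$N$. As in Lemma \ref{lem:shadow}, we have
$\Phi^N_{0,\tau}(y',f^N)=\Phi^N_{0,\tau}(y)$ on $\Omega_0$. By Proposition
\ref{prop:local}, replacing $f^N$ by $P_{\le N}f^N$ changes the left-hand side by
$O(N^{-\kappa_0})$ in $\Cs^{-\kappa_0}$.

Now $\Phi^N(y',P_{\le N}f^N)$ solves \eqref{SAHN} with the noise $(\xi,\zeta)+f^N$. We apply
Girsanov's theorem and the Cauchy-Schwarz inequality, and let $N\to\infty$. For Lipschitz
$\varphi\colon\Cs^{-\kappa_0}\to[0,1]$, this gives
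\[
\E\varphi(U(\tau))-\tfrac14\le C(R)\big(\E\varphi(U'(\tau))\big)^{1/2}.
\]
The inequality extends to indicators of Borel sets by approximation, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofthm}

\emph{First step: Global existence.} Any fixed $U_0\in\Cs^{-\kappa}\times\Cs^{-\kappa}$
satisfies Hypothesis \ref{hyp} with $\Q=\bP$ for all large $\Lambda$. Letting
$\Lambda\to\infty$ in Proposition \ref{prop:main} gives existence on $[0,T]$ almost surely.
The convergence of the approximations was noted after Proposition \ref{prop:local}.

\medskip
\emph{Second step: Uniform bounds.} We have
$\|e^{T\Delta}A_0\|_{\GC^{-\kappa}}\le C+Ce^{-T}\|A_0\|_{\GC^{-\kappa}}$ with $C$
independent of $T$. Fix $T$ with $Ce^{-T}\le\frac13e^{-\omega T}$, and put
\begin{gather*}
U_k=U(kT),\qquad\cN_k=\cN(U_k),\qquad
D_k=\sup_{s\le T}\|A(kT+s)-e^{s\Delta}A(kT)\|_{\Cs^{-\kappa}},\\
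\Xi_k=\big(\max(e^{2\omega T}\cN_{k+1},D_k^2)-\cN_k\big)_+ .
\end{gather*}
We apply Proposition \ref{prop:tail} at time $kT$, with $\eps=\frac13e^{-2\omega T}$ and
$\Lambda=\cN_k+\lambda$. It shows that
\begin{equation}\label{eq:Xi}
\bP(\Xi_k>\lambda\mid\mathcal F_{kT})\le Ce^{-c\lambda}\qquad(\lambda\ge0).
\end{equation}
By definition, $\cN_{k+1}\le e^{-2\omega T}(\cN_k+\Xi_k)$ and $D_k^2\le\cN_k+\Xi_k$.
Therefore
\begin{equation}\label{eq:iterate}
\max(\cN_k,\cN_{k+1},D_k^2)\le e^{-2\omega kT}\cN_0+w_k^2,\qquad
w_k^2:=\sum_{j\le k}e^{-2\omega(k-j)T}\,\Xi_j,
\end{equation}
and $\|w_k^2\|_{L^p(\Omega)}\lesssim p$. This proves the bound on $A$ in \ref{it:uniform}.
Given $t\ge1$, choose $k$ with $t-kT\in[1,T+1]$ and apply Proposition \ref{prop:tail} once
more. Both $\|\phi(t)\|_{\GC^{-\alpha}}^{1/\theta(\alpha)}$ and $\cN(\phi(t))$ exceed
$\cN_k$ by at most a random variable with exponential tails. This proves the bound on
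$\phi$, and also
\begin{equation}\label{eq:tight}
\sup_{t\ge1}\E\,\cN(U(t))\lesssim\cN_0 .
\end{equation}

\emph{Third step: Mixing.} We use Harris' theorem in the following form
\cite[Section 3]{H21}; see also \cite{HM11}. Let $\mathsf P$ be a Markov kernel and let
$V\ge1$ satisfy $\mathsf PV\le\gamma V+C$ with $\gamma<1$. Suppose that
$\|\mathsf P(x,\cdot)-\mathsf P(y,\cdot)\|_{\mathrm{TV}}$ is bounded away from $1$ on each
sublevel set of $V$. Then $\mathsf P$ has a unique invariant probability measure $\pi$, and
\begin{equation}\label{eq:harris}
|\mathsf P^kg-\pi(g)|\le Ce^{-ck}V\qquad\text{whenever }|g|\le V.
\end{equation}
By the second step and Lemma \ref{lem:overlap}, this applies to the chain $[U_k]$ with
$V=\cN^{1/2}$. Uniqueness implies that $\pi$ is invariant for all times. The distance to
$\pi$ is non-increasing in time, and \ref{it:mix} follows.

\medskip
\emph{Fourth step: Diffusive growth.} The function
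$g([U_0])=\E[\avg A(T)-\avg A_0]$ is well-defined on orbits, and $|g|\lesssim V$. The
equation is invariant under the charge conjugation
$(A,\phi,\xi,\zeta)\mapsto(-A,\bar\phi,-\xi,\bar\zeta)$. This map changes the sign of $g$,
and it preserves $\pi$ by uniqueness. Hence $\pi(g)=0$. By \eqref{eq:harris}, the function
$\hat g=\sum_{k\ge0}\mathsf P^kg$ satisfies $|\hat g|\lesssim V$. With
\[
\Psi(U)=\avg A+\hat g([U]),
\]
the sequence $\Psi(U_k)$ is a martingale. By \eqref{eq:iterate}, its increments obey
$|d_k|\le Ce^{-\omega kT}\cN_0^{1/2}+Cw_k$.

We truncate $d_k$ at the level $Ce^{-\omega kT}\cN_0^{1/2}$, and let $d_k'$ be the
remainder minus its conditional mean. Then $\sum_k|d_k-d_k'|\lesssim\cN_0^{1/2}$ and
\[
\Sigma_n:=\sum_{k<n}\big(|d_k'|^2+\E[|d_k'|^2\mid\mathcal F_{kT}]\big)
\lesssim n+\sum_{k<n}\Xi_k .
\]
By \eqref{eq:Xi}, we have $\Sigma_n\le C(n+\lambda)$ with probability at least
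$1-e^{-\lambda}$. We claim that
\[
\bP\Big(\Big|\sum_{k<n}d_k'\Big|>C\sqrt{n\lambda}\Big)\le5e^{-\lambda}.
\]
For $\lambda\ge n$, this is the Cauchy-Schwarz inequality. For $\lambda\le n$, we apply to
each component the martingale inequality
$\bP(|M_n|\ge x,\ [M]_n+\langle M\rangle_n\le y)\le2e^{-x^2/(2y)}$ from
\cite[Theorem 2.1]{BT08}. Consequently,
$\|\Psi(U_n)-\Psi(U_0)\|_{L^p(\Omega)}\lesssim\cN_0^{1/2}+\sqrt{np}$. For
$t\in[nT,(n+1)T]$, we have
\begin{equation}\label{eq:avg}
\|A(t)-\Psi(U_n)\|_{\Cs^{-\kappa}}\lesssim\cN_n^{1/2}+D_n,
\end{equation}
and \ref{it:growth} follows from \eqref{eq:iterate}. \qed

\section{Lower bounds}\label{sec:lower}

In this section, we apply the estimates of Section \ref{sec:apriori} with deterministic
drifts, and deduce Theorem \ref{thm:lower}.

\begin{proposition}\label{prop:lower}
For every $\alpha>0$ there is $c>0$ with the following property. For every $R_0$ and all
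sufficiently large $\Lambda$, there is $s\in(0,1]$ such that $\cN(U_0)\le R_0$ implies
\[
\bP\big(\|A(1)\|_{\GC^{-\kappa}}\ge c\Lambda^{1/2}\big)\ge e^{-3\Lambda},\qquad
\bP\big(\|\phi(s)\|_{\GC^{-\alpha}}\ge c\Lambda^{\theta(\alpha)}\big)\ge e^{-3\Lambda}.
\]
\end{proposition}

\begin{proof}
Let $T=1$. After a gauge transformation, $|P_{\le L}U_0|\le\ell^2$ for large $\Lambda$. By
\eqref{eq:entropy}, it suffices to find, for each of the two events, a measure $\Q$ with
$\Ent(\Q)\le\Lambda$ under which it has probability at least $\frac12$.

\emph{First step: The connection.} Take $h=\frac1{10}\Lambda^{1/2}(\cos x_2,0)$, $u=0$ and
$E=\Lambda^{1-\kappa/4}$. By \eqref{eq:mainA}, we have
$A(1)=(1-e^{-1})h+\OQ(E^{1/2})$ in $\Cs^{-\kappa}$. This gives the first bound.

\emph{Second step: The drift for the scalar field.} Let $\eps$ be small, let $m$ be large
depending on $\eps$ and $R_0$, and set
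\[
s=m^{1-q},\qquad M\in\{\tfrac12,\ \eps s^{-1/2}\},\qquad\Lambda=\frac{m^2}{sM^2}.
\]
The first choice of $M$ produces a constant and the second a bump. We have $s\le m^{-2}$
and $\Lambda\lesssim m^{q+1}$, so that $\ell\lesssim m^{1/150}$ and
\begin{equation}\label{eq:musmall}
\int_0^s\mu^2\,dt\lesssim\Lambda^{6\delta}(s\Lambda)^{1/2}\lesssim m^{7/5}.
\end{equation}
Let $g$ be the kernel of $P_{\le M}$ and let
$\tilde g=|g|+M^{-1}|\nabla g|+M^{-2}|\Delta g|$. Then $\|g\|_{L^2}\sim M$ and
$\|\tilde g\|_{L^r}\lesssim M^{2-2/r}$. We take
\[
h=0,\qquad u=\eps ms^{-1}M^{-2}\,g\,\mathbf 1_{[0,s]}.
\]
Then $P_{\le L}u=u$, $E:=\|u\|_{L^2_{t,x}}^2\sim\eps^2\Lambda$, and
$\int_0^s\langle u,g\rangle\,dt\sim\eps m$. For the rest of the proof, norms are taken over
$[0,s]\times\T^2$, and the constants in $\OQ$ do not depend on $\eps$. From \eqref{eq:Yq},
\begin{equation}\label{eq:lowpsi}
\|\psi\|_{L^\infty_tL_x^{q+1}}=\OQ\big((\eps/M)^{\frac2{q+1}}m\big).
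\end{equation}
The energy estimate bounds $A^{(1)}$ in $L^\infty_tL^2_x\cap L^4_{t,x}$ by
$Cs^{1/2}\|F\|_{L^2_{t,x}}$. By \eqref{eq:A} and \eqref{eq:Fbound},
\begin{equation}\label{eq:lowA}
\|\tilde A\|_{L^\infty_tL^2_x}=\OQ(\ell^2+\eps m/M),\qquad
\|\tilde A\|_{L^4_{t,x}}=\OQ(\ell^2s^{1/4}+\eps m/M).
\end{equation}

\emph{Third step: Testing the equation.} We test \eqref{eq:psi} against $g$ and claim that
\begin{equation}\label{eq:claim}
\langle\psi(s),g\rangle=\int_0^s\langle u,g\rangle\,dt+\OQ\big(\eps^{1+\frac2{q+1}}m\big).
\end{equation}
The initial data and the martingale contribute $\OQ(m^{7/10})$, by \eqref{eq:musmall}. By
Lemma \ref{lem:Theta},
\[
\iint(|H|+|G|^2)\tilde g\lesssim\Lambda^{(1-3\delta)/2}s^{1/2}M=\Lambda^{-3\delta/2}m.
\]
By \eqref{eq:lowpsi}, the terms $|\psi|^{q-1}\psi$ and $\mathcal P$ contribute
$\OQ(\eps^{2q/(q+1)}m)$. All of these are acceptable, and it remains to bound
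$J=\int_0^s\langle\D\psi+G,\D g\rangle\,dt$.

Suppose that $M=\frac12$, so that $g$ is constant and $\D g=i\tilde Ag$. We use
\eqref{eq:ito} with $r=2$. The time integral of the first term on its right-hand side is
at most
\[
Cm^{7/5}+Cs^{1/2}\big(1+\|\psi\|_{L^\infty_tL^2_x}\big)\|\cH\|_{L^2_{t,x}}=\OQ(\eps m^2).
\]
Hence $\|\D\psi\|_{L^2_{t,x}}=\OQ(\eps^{1/2}m)$ by Lemma \ref{lem:lenglart}. Moreover,
$\|G\|_{L^2_{t,x}}^2\lesssim(s\Lambda)^{1/2}\lesssim m$, and
$\|\tilde A\|_{L^2_{t,x}}=\OQ(\eps)$ by \eqref{eq:lowA}. Thus $J=\OQ(\eps^{3/2}m)$.

Suppose now that $M=\eps s^{-1/2}$. Then $\|\tilde A\|_{L^4_{t,x}}=\OQ(1)$ by
\eqref{eq:lowA}. Moving both derivatives onto $g$, we find
\[
|J|\lesssim\iint\big((1+|\psi|)(M^2+|\tilde A|^2)+|G|^2\big)\tilde g .
\]
By \eqref{eq:lowpsi}, the function $(1+|\psi|)\tilde g$ is $\OQ(\eps^{2/(q+1)}m)$ in
$L^\infty_tL^1_x$ and $\OQ(\eps^{2/(q+1)}mM)$ in $L^\infty_tL^2_x$. Since
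$sM^2+s^{1/2}M\le2\eps$, we get $J=\OQ(\eps^{1+2/(q+1)}m)$. This proves \eqref{eq:claim}.

\emph{Fourth step: Conclusion.} Since $P_{>L}g=0$, we have
$\langle\phi(s),g\rangle=\langle\psi(s),g\rangle+O(\ell)$. We fix $\eps$ so small that
$|\langle\phi(s),g\rangle|\gtrsim\eps m$ with $\Q$-probability at least $\frac12$. On this
event, $\|\phi(s)\|_{\Cs^{-\alpha}}\gtrsim\eps mM^{-\alpha}$. For the two choices of $M$,
this is a constant multiple of $\Lambda^{1/(q+1)}$ and of $\Lambda^{1/2-(q-1)\alpha/4}$,
respectively. We use the larger one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By \eqref{eq:tight}, there is $R_0=R_0(\cM)$ such that
$\bP(\cN(U(t'))\le R_0)\ge\frac12$ for all $t'\ge1$. The moment bounds follow from
Proposition \ref{prop:lower} with $\Lambda=p$, and the Markov property at the times $t-1$
and $t-s$.

For the growth in time, let $v([U_0])=\E|\Psi(U_1)-\Psi(U_0)|^2$. Suppose that $v$ vanishes
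at an orbit $[y]$, and let $n\in\Z^2\setminus\{0\}$. Then $\Psi(U_1)$ almost surely equals
$\Psi(y)$ for the data $y$, and equals $\Psi(y)+n$ for the data $y^n$. This contradicts
Lemma \ref{lem:overlap}. Hence $v>0$ everywhere, and Theorem \ref{thm:main}\ref{it:mix}
gives
\[
\liminf_{k\to\infty}\frac1k\E|\Psi(U_k)-\Psi(U_0)|^2
=\liminf_{k\to\infty}\frac1k\sum_{j<k}\E\,v([U_j])\ge\pi(\min(v,1))>0 .
\]
We conclude by \eqref{eq:avg} and \eqref{eq:iterate}.
\end{proof}

\appendix
\section{Quantitative local theory}\label{app}

We prove Proposition \ref{prop:local}, and may take $s=0$. The expansion and the
cancellation between resonances are those of \cite[Section 4]{BC24} and \cite{BC23}. Our
only purpose is to keep track of the constants. In this appendix,
$(X,Z)=P_{\le N}\I[\bxi]$, and repeated indices are summed.

\subsection{Stochastic estimates}

We measure $X$ and $Z$ in $C_t\Cs^{-\kappa_0}$, and $W=\Pp\I[\Im(\bar Z\nabla Z)]$ in the
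parabolic H\"older space of order $\frac12$. In $L_t^{1/\kappa_0}\Cs^{-\kappa_0}$, we
measure
\begin{equation}\label{eq:list}
\begin{gathered}
XZ,\qquad|X|^2-\sigma_N^2,\qquad(|X|^2-\sigma_N^2)Z,\qquad
\wick{Z^j\bar Z^k}\quad(j+k\le q),\\
\Upsilon_{ij}=4\Re\big(\bar Z\,\partial_i\partial_j\I[Z]\big)+\delta_{ij}|Z|^2,\qquad
\Upsilon'_i=4\Re\big(\bar Z\,\partial_i\partial_j\I[X_jZ]\big)+X_i|Z|^2 .
\end{gathered}
\end{equation}
We claim that, for every small $\eps>0$, the $n$-th Fourier coefficient of each object in
\eqref{eq:list} has second moment $O(t^{-\eps}\jp n^{-2+\eps})$.

For the chaos components without contractions, this follows from
$\sum_{n_1+\dots+n_k=n}\prod_i\jp{n_i}^{-2}\lesssim\jp n^{-2+\eps}$. The operator
$\partial_i\partial_j\I$ is harmless, since $\int_0^\infty|n|^2e^{-t|n|^2}dt\le1$. In the
first line of \eqref{eq:list}, contractions only produce powers of
$\sigma_N^2-\E|Z(t)|^2$ and $\sigma_N^2-\E|X(t)|^2$. These are sums over $k\in\Z^2$ of
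terms $O(\jp k^{-4}+\jp k^{-2}e^{-t|k|^2})$.

For the second line, let $v_k(t)=\int_0^te^{-2s|k|^2}ds$. The identity
$2|k|^2\int_0^te^{-2(t-s)|k|^2}v_k(s)\,ds=v_k(t)-te^{-2t|k|^2}$ and the symmetries of $\Z^2$
give
\[
\E\Upsilon_{ij}(t)=\frac{\delta_{ij}}{4\pi^2}\sum_k\rho(k/N)^2\,te^{-2t|k|^2},
\]
whose terms are $O(t^{-\eps/2}\jp k^{-2-\eps})$. The first chaos component of
$\widehat{\Upsilon'_i}(t,n)$ equals $\E[\Upsilon_{ij}(t)]\widehat X_j(t,n)$ minus
\[
\frac1{\pi^2}\sum_k\rho(k/N)^2\int_0^tv_k(s)e^{-(t-s)|k|^2}
\big(a_{ij}(k+n)\widehat X_j(s,n)-a_{ij}(k)\widehat X_j(t,n)\big)\,ds,
\]
where $a_{ij}(k)=k_ik_je^{-(t-s)|k|^2}$. In $L^2(\Omega)$, each summand is
$O(\jp k^{-2}\jp n^{-1})$. For $|k|\ge2\jp n$, it is also $O(|k|^{-3})$, by the mean value
theorem and $\E|\widehat X(t,n)-\widehat X(s,n)|^2\lesssim|t-s|$. This proves the claim.

Next, $\Im(\bar Z\nabla Z)$ has mean zero. The computation \eqref{eq:Wvar} gives
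\[
\E|\widehat W(t,n)-\widehat W(s,n)|^2\lesssim\min(|t-s|,\jp n^{-2})\jp n^{-2+\eps}.
\]
In the difference between the objects for $N$ and $2N$, some frequency is at least $N$.
Since all sums above converge with room to spare, this difference gains a small power of
$N$. All objects are stationary in space. Hypercontractivity, Besov embeddings and
Kolmogorov's criterion now show that the collection $\mathbb X_N$ of all objects converges,
and that for some $\eps_0>0$,
\[
\cR_0(t):=\sup_N\big(\|\mathbb X_N\|_{[0,t]}
  +N^{\eps_0}\|\mathbb X_N-\mathbb X_\infty\|_{[0,t]}\big)
\]
satisfies $\|\cR_0(1)\|_{L^p(\Omega)}\lesssim p^{q/2}$. This is the required tail bound.

\subsection{The fixed point argument}

We write $A=X+a$ and $\phi=Z+v$, where $v=v_1+w$ and $v_1=2i\I[\nabla\cdot(XZ+aZ)]$. With
$\mathcal K_i(a)=\partial_i\partial_j\I[a_jZ]-a_j\partial_i\partial_j\I[Z]$, the equations
become
\begin{align*}
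(\partial_t-\Delta)w={}&2iA\cdot\nabla v-(|A|^2-\sigma_N^2-\sfm)\phi
  -\wick{|\phi|^{q-1}\phi}+f_2,\\
(\partial_t-\Delta)(a+\sfg W)={}&-\sfg\Pp\Big[\Upsilon'+\Upsilon a
  +4\Re(\bar Z\mathcal K(a))+2\Im(\bar Z\nabla w)+\Im(\bar v\nabla v)\\
&\hspace{4em}+A\big(2\Re(\bar Zv)+|v|^2-\tfrac1{8\pi}\big)\Big]+f_1 .
\end{align*}
Let $\beta=10\kappa_0$ and
$\|\cdot\|_{(\gamma)}=\sup_tt^{(\gamma+\kappa_0)/2}\|\cdot\|_{\Cs^\gamma}$. We solve for
$(a,w)$, with $a$ divergence-free, in the ball of radius $CR$ for the norm
\[
\|a\|_{(\beta)}+\sup_{s<t}s^{\frac{\beta+\kappa_0}2}
\frac{\|a(t)-a(s)\|_{L^\infty}}{(t-s)^{\beta/2}}+\|w\|_{(\beta)}+\|w\|_{(1+\beta)} .
\]
The linear part $e^{t\Delta}y+\I[f]$ has norm $\lesssim|(y,f)|$, and $W$ contributes
$O(\tau^{1/5}R)$. Schauder estimates give $\|v_1(t)\|_{\Cs^{2/3}}\lesssim t^{1/10}R^2$, and
hence $\|v\|_{(\beta)}+\|v\|_{(2/3)}\lesssim R^2$.

We now estimate the commutator. With $r=t-s$, it is the integral over $s\in(0,t)$ of
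\[
[\partial_i\partial_je^{r\Delta},a_j(s)]Z(s)
+(a_j(s)-a_j(t))\,\partial_i\partial_je^{r\Delta}Z(s).
\]
If $p_r$ is the heat kernel, then $\nabla^2p_r(x-\cdot)(a(\cdot)-a(x))$ has
$B^{\kappa_0}_{1,1}$-norm $\lesssim r^{-1+(\beta-\kappa_0)/2}\|a\|_{\Cs^\beta}$. Up to a
factor $CR^2s^{-(\beta+\kappa_0)/2}$, the integrand is therefore bounded by
$r^{-1+(\beta-\kappa_0)/2}$ in $L^\infty$. Without using any cancellation, it is bounded by
$r^{-1-(\beta+\kappa_0)/2}$ in $\Cs^\beta$. Interpolation gives
$\|\mathcal K(a)(t)\|_{\Cs^{2\kappa_0}}\lesssim R^2t^{-\beta}$.

Since $A$ is divergence-free, the high-high part of $A\cdot\nabla v$ is the divergence of
the high-high part of $Av$. This gives the null-form estimate
$\|A\cdot\nabla v\|_{\Cs^{-2/5}}\lesssim\|A\|_{\Cs^{-\kappa_0}}\|v\|_{\Cs^{2/3}}$ of
\cite[Lemma 4.4]{BC24}. Also
$\|\bar v\nabla v\|_{\Cs^{-2/5}}\lesssim\|v\|_{\Cs^{2/3}}^2$. After expanding the
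polynomials, every other nonlinear term is a product of at most one object of regularity
$-\kappa_0$ with factors $a$, $v$, $\bar v$, $\nabla w$ or $\mathcal K(a)$, all of which lie
in $\Cs^{2\kappa_0}$.

Apart from $f$, both right-hand sides are thus bounded in $\Cs^{-2/5}$ by
$t^{-7/10}\lambda(t)$, where $\|\lambda\|_{L^{1/\kappa_0}}\le R^C$. For
$0\le\gamma\le1+\beta$,
\[
\int_0^t(t-s)^{-\frac\gamma2-\frac15}s^{-\frac7{10}}\lambda(s)\,ds
\lesssim t^{\frac1{10}-\kappa_0-\frac\gamma2}R^C .
\]
The nonlinear part of the fixed point map is therefore $O(\tau^{1/20}R^C)$, both in the
above norm and in $L^\infty_{t,x}$. It is a polynomial in $(a,w,\mathbb X_N)$, so its
derivatives obey the same bound. If $C_0$ is large, the contraction principle gives a
solution which depends smoothly on $(y,f,\mathbb X_N)$. The function
$V^N=(a,v)-e^{t\Delta}y-\I[f]$ and its derivatives in $(y,f,\mathbb X_N)$ are
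$O(\tau^{1/20}R^C)$ in $L^\infty_{t,x}$. All assertions of Proposition \ref{prop:local}
follow. \qed

\end{document}
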